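\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bw}{\mathbf w}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\boldsymbol\eta}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fC}{\mathfrak C}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{Critical zeros of linear combinations of Dirichlet $L$-functions:\\ a short proof}
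\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a real linear combination of $N$ normalized Dirichlet $L$-functions whose characters are primitive and have the same parity. Making a theorem of Selberg explicit, Dousselin bounded the proportion of zeros of $F$ on the critical line from below, by about $2.16\times10^{-6}/(N\log N)$ when $N$ is large. We give a short proof of the stronger bound $10^{-5}/N$, valid for every $N$. One more step gives the bound $10^{-5}$, independent of $N$.
\end{abstract}

\section{Introduction}

\subsection{Selberg's method for one $L$-function}

In 1942, Selberg \cite{Se42} showed that the critical line carries a positive proportion of the zeros of $\zeta(s)$. He multiplied Hardy's function by $|\eta|^2$, where the \emph{mollifier} $\eta$ is a Dirichlet polynomial imitating $\zeta^{-1/2}$, and found sign changes of the product in intervals of length $\asymp1/\log T$. Other methods give better proportions: Levinson \cite{Le} obtained $1/3$, and pair correlation has recently given more than $2/3$ \cite{AF}, whereas Pearce-Crump's optimization of Selberg's method gives $6.78\%$ \cite{PC}. The advantage of Selberg's sign changes is that they survive a small perturbation of the function. This makes them suitable for linear combinations.

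\subsection{Linear combinations}

Let $\chi_1,\dots,\chi_N$ be distinct primitive characters of conductors $q_1,\dots,q_N$, with $\chi_j(-1)=(-1)^{\mathfrak a}$ for a common $\mathfrak a\in\{0,1\}$. Choose $\varepsilon_j$ of modulus $1$ so that
\begin{equation}\label{completed}
\varepsilon_j(q_j/\pi)^{s/2}\,\Gamma\Big(\frac{s+\mathfrak a}2\Big)L(s,\chi_j)
\end{equation}
is real on the critical line. As in \cite[Section 2]{Do}, a linear combination means a function
\begin{equation}\label{F}
F(s)=\sum_{j=1}^Nc_j\varepsilon_jq_j^{s/2-1/4}L(s,\chi_j),\qquad c_j\in\RR\setminus\{0\}.
\end{equation}
Let $N(T,F)$ count its non-trivial zeros with ordinate in $(0,T)$, let $N_0(T,F)$ count those on the critical line, and put
\[
\kappa_F=\liminf_{T\to\infty}\frac{N_0(2T,F)-N_0(T,F)}{N(2T,F)-N(T,F)}.
\]

Bombieri and Hejhal \cite{BH} showed that almost all zeros of such combinations are on the line, assuming the Generalized Riemann Hypothesis and a spacing hypothesis. Selberg \cite{Se99} proved unconditionally that $\kappa_F\gg1/N^2$. Rezvyakova \cite{Re} carried his method over to Hecke $L$-functions of degree two, where she obtained a proportion $\gg1/N$ with an unspecified constant. The main theorem of Dousselin \cite[Theorem 1.1]{Do} states that
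\begin{equation}\label{Do}
\kappa_F\ge2\pi\Big(\frac1{2\fA}-4N\,\frac{\fC_1(\fA)+\fC_2}{\fA^3}\Big)
\qquad(0<\varkappa<\tfrac18,\ \ 0<\theta<1,\ \ \fA>1/\varkappa),
\end{equation}
where $\fC_1(\fA)$ and $\fC_2$ are explicit positive quantities depending on $\varkappa$ and $\theta$ (see Section \ref{comp}). For $N=1$ he replaces $4(\fC_1+\fC_2)$ by $(\sqrt{\fC_1}+\sqrt{\fC_2})^2$. For two characters of the same conductor, Lamzouri \cite{Lam} has recently reached $31\%$ through pair correlation. That result does not cover $N\ge3$.

The purpose of this paper is to give a short proof of the following.

\begin{theorem}\label{main}
Every $F$ of the form \eqref{F} satisfies $\kappa_F\ge10^{-5}/N$. In particular \eqref{Do} holds for all admissible $\varkappa,\theta,\fA$, and so does its refinement for $N=1$.
\end{theorem}

One additional step, not needed for Theorem \ref{main}, removes the dependence on $N$. We know of no earlier unconditional bound with this property.

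\begin{theorem}\label{uniform}
Every $F$ of the form \eqref{F} satisfies $\kappa_F\ge10^{-5}$.
\end{theorem}

\begin{remark}
The proof in \cite{Do}, which like that in \cite{Re} follows the plan of \cite{Se99}, has three heavy parts. We replace each of them.
\begin{enumerate}
\item Selberg's fourfold arithmetic sums \cite[Sections 4, 7 and 8]{Do} do not appear. Instead we apply Minkowski's inequality to a random Euler product (Lemma \ref{euler}).
\item The asymptotic formula for the shifted twisted second moment and Gabriel's convexity theorem \cite[Sections 5 and 6]{Do} give way to an elementary upper bound (Theorem \ref{twist}).
\item The Selberg--Tsang theorems on the distribution of $\log|L|$ \cite[Section 3]{Do}, which rest on zero-density estimates, are not used. To see that $L_j$ dominates, we only need \emph{upper} bounds for its mollifier and for the other $L_k$. These follow from the same tools (Lemma \ref{dom}).
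\end{enumerate}
From number theory we quote only the approximate functional equation \eqref{afe}, the zero count \eqref{count}, Mertens' estimates in arithmetic progressions, and the bound $1/\zeta(1+z)\ll|z|$ for $\Re z>0$ \cite[\S3.6]{Ti}.
\end{remark}

\begin{remark}
Several ideas are borrowed. The mollifier and the test for sign changes are Selberg's, with the weight used in \cite{Do}. The principle that one $L$-function dominates locally comes from \cite{BH,Se99}. Cutting the approximate functional equation of a mollified function by rational frequency, and using the spacing of those frequencies, is done in \cite{PC}, following Zhuravlev. Writing a weight as a superposition of powers $n^{-z}$ is standard in sieve theory (see \cite[Appendix D]{GT}), and random Euler products are used to bound GCD sums in \cite{LR}. Deriving one-sided bounds for $\log|L|$ from a twisted moment is an idea of Radziwi{\l}{\l} and Soundararajan \cite{RS15,RS17}. Section \ref{secuniform} is in the spirit of the weighted central limit theorems of \cite{BELP}.
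\end{remark}

\section{Notation and plan of the proof}

Throughout, $T\to\infty$, the number $A\ge1600$ is fixed, and implied constants may depend on $F$ and $A$. We put
\[
\ell=\log T,\qquad\delta=1/\ell,\qquad V=\log\log T,\qquad H=A/\ell,\qquad
\av f(t)=\frac1H\int_0^Hf(t+u)\dd u.
\]
We write $\PP_T$, $\E_T$ and $\|\cdot\|_T$ for probability, mean and $L^2$ norm when $t$ is uniform on $[T,2T]$. Our mean value estimates use only that $t$ runs over an interval of length $T$ inside $[T,3T]$. They therefore hold uniformly when $t$ is replaced by $t+u$ with $0\le u\le H$.

The argument principle gives the standard formula
\begin{equation}\label{count}
N(2T,F)-N(T,F)\sim T\ell/(2\pi).
\end{equation}
Let $L_j(t)=L(\frac12+it,\chi_j)$, and let $\vartheta_j(t)$ be a continuous argument of the factor in front of $L(s,\chi_j)$ in \eqref{completed}, at $s=\frac12+it$. By Stirling's formula, $\vartheta_j'(t)=\ell/2+O(1)$ for $t\asymp T$. The functions
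\[
Z_j=e^{i\vartheta_j}L_j,\qquad\mathcal F=\sum_jc_jZ_j
\]
are real, and $|\mathcal F(t)|=|F(\frac12+it)|$. We shall count the sign changes of $\mathcal F$.

Write $\zeta(s)^{-1/2}=\sum\lambda(n)n^{-s}$, so that $|\lambda(n)|\le1$. Let $W(n)$ be $1$ for $n\le T^{1/100}$, be $0$ for $n\ge T^{1/10}$, and interpolate linearly in $\log n$ in between. Set
\[
\eta_j(t)=\sum_n\frac{\lambda(n)\chi_j(n)W(n)}{n^{1/2+it}},\qquad Y_j=Z_j|\eta_j|^2,\qquad
R_j=|\av{Y_j}|+|\av{L_j\eta_j^2-1}|.
\]
Since $|Y_j|=|L_j\eta_j^2|$, the inequality $R_j(t)<1$ forces $|\av{Y_j}|<\av{|Y_j|}$, and hence a sign change of $Z_j$ in $(t,t+H)$. Our main estimate shows that this happens often.

\begin{proposition}\label{prop}
For each $j$ we have $\|Y_j\|_T\ll1$ and
\[
\|R_j\|_T\le36\Big(\frac{10}{\sqrt A}+\frac{340}A\Big)+o(1).
\]
\end{proposition}

In Section \ref{general} we deduce Theorem \ref{main} from this proposition and a dominance lemma. Sections \ref{prelim} and \ref{mean} provide two tools, from which the proposition and the lemma follow in Sections \ref{secprop} and \ref{secdom}. Section \ref{secuniform} proves Theorem \ref{uniform}, and Section \ref{comp} compares our constant with \eqref{Do}.

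\section{From one $L$-function to a combination}\label{general}

We decide which $L$-function dominates by looking at small primes only. Let
\[
y=T^{1/V^2},\qquad P_j(t)=\sum_{p\le y}\frac{\chi_j(p)}{p^{1/2+it}}.
\]
Partition $[T,2T]$ into sets $S_1,\dots,S_N$ by putting $t\in S_j$ when $j$ is the first index maximizing $\Re P_j(t)$.

\begin{lemma}\label{dom}
If $k\ne j$ then, uniformly for $0\le u\le H$,
\[
\PP_T\big(t\in S_j\ \text{ and }\ |L_k\eta_j^2|(t+u)>1/V\big)=o(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B$ be the set of $t\in[T,2T]$ such that $\mathcal F$ has no sign change in $(t,t+H)$, and let $B_j=B\cap S_j$. Put
\[
E_j=\min\Big(|Y_j|,\ \sum_{k\ne j}|c_k/c_j|\,|L_k\eta_j^2|\Big).
\]
Lemma \ref{dom}, the bound $\|Y_j\|_T\ll1$ and the Cauchy--Schwarz inequality give $\E_T(\one_{S_j}\av{E_j})=o(1)$.

Let $t\in B_j$, and choose $\sigma=\pm1$ so that $\sigma\mathcal F/c_j\ge0$ on $(t,t+H)$. Multiplying by $|\eta_j|^2$, we see that $\sigma Y_j\ge-E_j$ on this interval, whence $|Y_j|\le\sigma Y_j+2E_j$. Therefore, on $B_j$,
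\[
1\le\av{|Y_j|}+|\av{L_j\eta_j^2-1}|\le R_j+2\av{E_j}.
\]
Integrating over $B_j$, we obtain
\begin{equation}\label{key}
\PP_T(B_j)\le\E_T(\one_{B_j}R_j)+o(1).
\end{equation}
By the Cauchy--Schwarz inequality, this implies $\PP_T(B_j)\le\|R_j\|_T^2+o(1)$.

Take $A=3\times10^5N$. Proposition \ref{prop} gives $\|R_j\|_T\le0.7/\sqrt N$ for large $T$, so $\PP_T(B)\le0.49+o(1)$. A given sign change lies in $(t,t+H)$ for a set of $t$ of measure $H$. Hence $\mathcal F$ has at least $(0.51-o(1))T/H$ sign changes in $(T,2T)$, and \eqref{count} yields
\begin{equation}\label{end}
\kappa_F\ge\frac{2\pi\times0.51}A>\frac3A.
\end{equation}
This is the bound $10^{-5}/N$. We check in Section \ref{comp} that it exceeds Dousselin's bounds.
\end{proof}

\section{Preliminary results on random Euler products}\label{prelim}

We drop the index $j$ when only one character is involved. Let the $\omega(p)$ be independent and uniform on the unit circle, and extend $\omega$ multiplicatively to the positive rationals. The variables $\omega(r)$ are orthonormal. We write $\E$ and $\|\cdot\|_m$ for the mean and the $L^m$ norm in $\omega$.

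The \emph{model} of a finite sum $w(t)=\sum a(\rho)\rho^{-it}$, with positive rational \emph{frequencies} $\rho$, is
\[
\bw(z)=\sum a(\rho)\omega(\rho)\rho^{-z}.
\]
Models are always written in bold. The model of a product is the product of the models, and for real $z$ the model of $\overline w$ is $\overline{\bw(-z)}$. For $\Re z>0$ we also put
\[
\bL(z)=\prod_p\big(1-\chi(p)\omega(p)p^{-1/2-z}\big)^{-1}.
\]

Suppose that $X_p=d_p\omega(p)+O(1/p)$ is a function of $\omega(p)$ with mean zero, where $d_p\ll p^{-1/2}$ and $\sum|d_p|^2<\infty$. Then $\sum X_p$ converges almost surely. For fixed real $m$, Taylor's formula gives $\E|e^{X_p}|^m=\exp(m^2|d_p|^2/4+O(p^{-3/2}))$. By independence, $\prod e^{X_p}$ converges in every $L^m$ with $1\le m<\infty$, and
\begin{equation}\label{moments}
\E\Big|\prod_pe^{X_p}\Big|^m\asymp_m\exp\Big(\frac{m^2}4\sum_p|d_p|^2\Big)\qquad(m\in\RR).
\end{equation}
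This applies to all powers of $\bL(z)$, defined factor by factor. In particular
\[
\bL(z)=\sum_n\frac{\chi(n)\omega(n)}{n^{1/2+z}},\qquad\bL(z)^{-1/2}=\sum_n\frac{\lambda(n)\chi(n)\omega(n)}{n^{1/2+z}},
\]
where the series converge in $L^2$, uniformly on each vertical line.

\begin{lemma}\label{euler}
For $\alpha\in\{0,\pm\delta\}$ and large $T$, we have $\|\bL(\delta)^{1/2}\be(\alpha)\|_4\le6$.
\end{lemma}

\begin{proof}
Put $z=10\delta(1+i\tau)$ with $\tau\in\RR$. By Perron's formula,
\[
W(n)=\frac1{2\pi i}\int_{\Re z=10\delta}\frac{T^{z/10}-T^{z/100}}{0.09\,\ell\,z^2}\,n^{-z}\dd z=\int_\RR n^{-z}\Phi(\tau)\dd\tau,
\]
where
\[
|\Phi(\tau)|\le\frac{e+e^{1/10}}{1.8\pi(1+\tau^2)}\le\frac{0.7}{1+\tau^2}.
\]
Consequently
\begin{equation}\label{superpose}
\bL(\delta)^{1/2}\be(\alpha)=\int_\RR\bQ_\tau^{1/2}\,\Phi(\tau)\dd\tau,\qquad\bQ_\tau=\frac{\bL(\delta)}{\bL(\alpha+z)}.
\end{equation}
For $|a|,|b|<1$, expanding a geometric series gives
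\begin{equation}\label{local}
\E\left|\frac{1-b\,\omega(p)}{1-a\,\omega(p)}\right|^2=1+\frac{|a-b|^2}{1-|a|^2}
\le1+\frac{|a-b|^2}{(1-|a|^2)(1-|b|^2)}=\frac{|1-\overline ab|^2}{(1-|a|^2)(1-|b|^2)}.
\end{equation}
Take $a=p^{-1/2-\delta}$ and $b=p^{-1/2-\alpha-z}$, and multiply over $p$. Every factor is at least $1$, so we may include the primes with $\chi(p)=0$. We find
\[
\|\bQ_\tau\|_2^2\le\frac{\zeta(1+2\delta)\,\zeta(1+18\delta)}{|\zeta(1+\delta+\alpha+z)|^2}.
\]
Now $|\delta+\alpha+z|^2\le144\delta^2(1+\tau^2)$. Also $1/\zeta(1+s)$ is $O(|s|)$ for $\Re s>0$, and is asymptotic to $s$ as $s\to0$. Hence
\begin{equation}\label{ratio}
\|\bQ_\tau\|_2^2\ll1+\tau^2\quad\text{uniformly},\qquad
\limsup_{T\to\infty}\|\bQ_\tau\|_2^2\le4(1+\tau^2)\quad\text{for each }\tau.
\end{equation}
Minkowski's inequality and dominated convergence now give
\[
\|\bL(\delta)^{1/2}\be(\alpha)\|_4\le\int_\RR\|\bQ_\tau\|_2^{1/2}|\Phi(\tau)|\dd\tau
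\le0.7\sqrt2\int_\RR\frac{\dd\tau}{(1+\tau^2)^{3/4}}+o(1).
\]
The last integral is at most $\int_\RR\min(1,|\tau|^{-3/2})\dd\tau=6$, and $0.7\sqrt2<1$.
\end{proof}

\section{Mean values on the critical line}\label{mean}

Let $q$ be the conductor of $\chi$. We use the classical approximate functional equation (Lavrik \cite{Lav}; for $q=1$ see \cite[Theorem 4.13]{Ti}): if $t\ge2$, $x_1,x_2\ge1$ and $2\pi x_1x_2=qt$, then
\begin{equation}\label{afe}
L(t)=\sum_{n\le x_1}\frac{\chi(n)}{n^{1/2+it}}+e^{-2i\vartheta(t)}\sum_{n\le x_2}\frac{\overline\chi(n)}{n^{1/2-it}}
+O_q\big((x_1^{-1/2}+x_2^{-1/2})\log t\big).
\end{equation}

\begin{lemma}\label{mvt}
Let $r$ run over the positive fractions with denominator at most $T^{1/5+o(1)}$, and let $x(t)\ll\sqrt T$ be non-decreasing. For any complex numbers $c(r)$,
\[
\E_T\Big|\sum_{r\le x(t)}c(r)r^{-it}\Big|^2\le(1+o(1))\sum_r|c(r)|^2.
\]
\end{lemma}

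\begin{proof}
At most $T$ fractions occur, and their logarithms are at least $T^{-9/10-o(1)}$ apart. Two given fractions $r\ne r'$ are both present on an interval of $t$, so their cross term contributes at most $(|c(r)|^2+|c(r')|^2)/(T|\log(r/r')|)$. Finally, $\sum_{r'\ne r}|\log(r/r')|^{-1}\le T^{9/10+o(1)}$ for each $r$.
\end{proof}

Call $w(t)=\sum a(\rho)\rho^{-it}$ \emph{short} if $\sum|a(\rho)|\le T^{1/10+o(1)}$ and each frequency is a fraction $h/k$ with $hk\le T^{1/5+o(1)}$. In that case
\begin{equation}\label{l1}
\sum_\rho|a(\rho)|(\rho^{1/2}+\rho^{-1/2})\le T^{1/5+o(1)}.
\end{equation}
The formal product $Lw$ is $\sum_rb(r)r^{-it}$, where
\begin{equation}\label{b}
b(r)=r^{-1/2}\sum_\rho a(\rho)\rho^{1/2}\chi(r/\rho)
\end{equation}
and $\chi$ is zero at non-integers. We define
\[
w_0(t)=\sum_{r\le T^{1/101}}b(r)r^{-it},\qquad M(w)=\max_\pm\|\bL(\delta)\bw(\pm\delta)\|_2.
\]

\begin{theorem}\label{twist}
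Let $w$ be short and $M=M(w)$. Then $\|Lw\|_T\ll M+1$. If $M\ll1$, then moreover
\[
\|\av{Lw-w_0}\|_T\le\frac{340M}A+o(1),\qquad\|\av{Zw}\|_T\le\frac{10M}{\sqrt A}+o(1).
\]
\end{theorem}

\begin{proof}
\emph{First bound.} Let $x(t)=\sqrt{qt/2\pi}$ and $0\le u\le H$. For each $\rho$, apply \eqref{afe} at height $t+u$ with $x_1=x(t+u)/\rho$ and $x_2=x(t+u)\rho$. Replacing $x(t+u)$ by $x(t)$ changes each sum by at most one term, which the error term absorbs. Multiply by $a(\rho)\rho^{-i(t+u)}$ and sum over $\rho$. By \eqref{l1}, the errors total $O(T^{-1/4+1/5+o(1)})$. Thus
\begin{equation}\label{split}
(Lw)(t+u)=D(t,u)+e^{-2i\vartheta(t+u)}\overline{D^*(t,u)}+o(1),\qquad D(t,u)=\sum_{r\le x(t)}b(r)r^{-i(t+u)},
\end{equation}
where $D^*$ is formed from $\overline w$ as $D$ is from $w$. Since $\overline w$ is short and $M(\overline w)=M$, every estimate below for $D$ also applies to $D^*$.

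By orthonormality,
\begin{equation}\label{rankin}
\sum_r|b(r)|^2r^{-2\delta}=\|\bL(\delta)\bw(\delta)\|_2^2\le M^2,\qquad\text{so}\qquad
\sum_{r\le\sqrt{qT}}|b(r)|^2\le(e+o(1))M^2.
\end{equation}
Lemma \ref{mvt} gives $\|D(\cdot,u)\|_T\ll M$, which proves the first bound.

\emph{Second bound.} Assume now that $M\ll1$. For $\nu=0,1,2$ we have
\[
e^{i\nu\vartheta(t+u)}=e^{i\nu\vartheta(t)}e^{i\nu u\ell/2}+O(H).
\]
The mean of $e^{i\xi u}$ over $0\le u\le H$ has modulus at most $\varphi(\xi)=\min(1,2/(H|\xi|))$. So Lemma \ref{mvt} gives
\begin{equation}\label{filter}
\Big\|\frac1H\int_0^He^{i\nu\vartheta(t+u)}D(t,u)\dd u\Big\|_T^2\le\sum_{r\le\sqrt{qT}}|b(r)|^2\,\varphi\Big(\frac{\nu\ell}2-\log r\Big)^2+o(1),
\end{equation}
and this remains true if the terms $r\le T^{1/101}$ are deleted from both sides. We use it with $\nu=0$ and those terms deleted, where $\varphi\le202/A$. We also use it for $D^*$ with $\nu=2$, where $\varphi\le(4+o(1))/A$. The second bound follows from \eqref{split} and \eqref{rankin}, because $206\sqrt e<340$.

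\emph{Third bound.} Here $\nu=1$, so we must show that the mass $|b(r)|^2$ does not concentrate near $r=\sqrt T$. This follows from periodicity. For two frequencies $\rho,\rho'$, write $\rho\mathbb Z\cap\rho'\mathbb Z=\rho_0\mathbb Z$. The function $\chi(r/\rho)\overline\chi(r/\rho')$ is supported on the points $r=n\rho_0$, and has period $q$ in $n$. Its sum over $0<r\le U$ is therefore a constant times $U$, plus $O(q)$. By \eqref{l1} and \eqref{b}, there is $\Delta\ge0$ independent of $U$ such that
\[
\sum_{r\le U}r|b(r)|^2=\Delta U+O(T^{2/5+o(1)})\qquad\text{for all }U>0.
\]
Let $g$ be integrable, supported in $[9\ell/20,\infty)$, and of total variation $O(1)$. Partial summation gives
\begin{equation}\label{flat}
\sum_r|b(r)|^2g(\log r)=\Delta\int_\RR g(\xi)\dd\xi+O(T^{-1/20+o(1)}).
\end{equation}
Taking $g(\xi)=e^{-2\delta\xi}\one_{\xi\ge\ell/2}$ and using \eqref{rankin}, we get $\Delta\ell\le2eM^2+o(1)$.

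Since $\int_0^\infty\varphi^2=4/H$, a second use of \eqref{flat} shows that the terms $r>T^{9/20}$ contribute to \eqref{filter} at most
\[
\Delta\big(4/H+O(1)\big)+o(1)\le8eM^2/A+o(1).
\]
For the other terms $\varphi^2\le(40/A)^2\le1/A$, so they contribute at most $eM^2/A+o(1)$. Thus the norm in \eqref{filter} is at most $3M\sqrt{e/A}+o(1)$. By \eqref{split} we have $Zw=e^{i\vartheta}D+\overline{e^{i\vartheta}D^*}+o(1)$, and the third bound follows because $6\sqrt e<10$.
\end{proof}

\section{Proof of Proposition \ref{prop}}\label{secprop}

The absolute values of the coefficients of $\eta$ sum to at most $2T^{1/20}$, so $\eta^2$ and $|\eta|^2$ are short. Their models at $\pm\delta$ are $\be(\pm\delta)^2$ and $\be(\pm\delta)\overline{\be(\mp\delta)}$. Lemma \ref{euler} and the Cauchy--Schwarz inequality give
\[
M(\eta^2)\le36,\qquad M(|\eta|^2)\le36.
\]
For $w=\eta^2$ we have $w_0=1$, because the coefficients of $\eta$ agree with those of $L^{-1/2}$ up to $T^{1/100}$. The proposition now follows from Theorem \ref{twist}. \qed

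\section{Proof of Lemma \ref{dom}}\label{secdom}

\emph{The sums $\Re P_j$ are far apart and vary slowly.} Let $G=(\Re P_j/\sqrt{V/2})_{j\le N}$. A fixed monomial in the coordinates of $G$ has frequencies $h/k$ with $hk\le T^{o(1)}$, and the absolute values of its coefficients sum to at most $T^{o(1)}$. Its mean over $t$ is therefore its constant term plus $o(1)$, and that term is the corresponding moment of $\bG(0)$. Now $\bG(0)$ is a sum of independent centred vectors of size $O(V^{-1/2})$. By Mertens' estimates, its covariances are
\[
\frac1V\,\Re\sum_{p\le y}\frac{\chi_j(p)\overline{\chi_k}(p)}p=\one_{j=k}+o(1).
\]
By the ordinary central limit theorem and the method of moments, $G$ converges in law, and with all moments, to a standard Gaussian vector $\mathcal G$ in $\RR^N$. In particular,
\begin{equation}\label{gap}
\PP_T\big(|\Re P_j-\Re P_k|\le V^{1/3}\big)=o(1)\qquad(j\ne k).
\end{equation}
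Also, by Lemma \ref{mvt}, for $0\le u\le H$,
\begin{equation}\label{slow}
\|P_j(t+u)-P_j(t)\|_T^2\ll H^2\sum_{p\le y}\frac{\log^2p}p\ll(H\log y)^2=o(1).
\end{equation}

\emph{Upper bounds for $L$ and $\eta$.} We drop the index and imitate $e^{\pm P}$ by
\[
w_\pm=(1\pm P/K)^K,\qquad K=2\lceil2V\rceil.
\]
These are short, since $y^K=T^{o(1)}$. Let $\alpha\in\{0,\pm\delta\}$. From $|1+z|^2\le\exp(2\Re z+|z|^2)$ and the Cauchy--Schwarz inequality, we get
\[
\|\bL(\delta)^{\mp1}\bw_\pm(\alpha)\|_2^4\le\E\big|\bL(\delta)e^{-\bP(\alpha)}\big|^{\mp4}\cdot\E\,e^{2|\bP(\alpha)|^2/K}.
\]
The second factor is at most $\sum_{m\ge0}(2V/K)^m\le2$, because the multinomial theorem gives
\begin{equation}\label{pmom}
\E|\bP(\alpha)|^{2m}\le m!\Big(\sum_{p\le y}p^{-1-2\alpha}\Big)^m\le m!\,V^m.
\end{equation}
The first factor is $V^{O(1)}$ by \eqref{moments}, since here
\[
\sum_p|d_p|^2\ll\delta^2\sum_{p\le y}\frac{\log^2p}p+\sum_{p>y}p^{-1-2\delta}\ll\log V.
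\]
Thus $\|\bL(\delta)^{\mp1}\bw_\pm(\alpha)\|_2\le V^{O(1)}$, and Theorem \ref{twist} gives $\|Lw_-\|_T\le V^{O(1)}$. Applying Lemma \ref{mvt} to $\eta\,(1+P/K)^{K/2}$, and then Lemma \ref{euler}, we also get
\[
\E_T|\eta^2w_+|\ll\E|\be(0)^2\bw_+(0)|\le\|\bL(\delta)\be(0)^2\|_2\,\|\bL(\delta)^{-1}\bw_+(0)\|_2\le V^{O(1)}.
\]
Finally $\|P\|_T^2\ll V$. By Markov's inequality, with probability $1-o(1)$ both $|Lw_-|$ and $|\eta^2w_+|$ are at most $\exp(V^{1/4})$, and $|P|\le V^{5/8}$. The last condition implies $\log|w_\pm|=\pm\Re P+O(V^{1/4})$. Hence, with probability $1-o(1)$,
\[
|L|\le\exp\big(\Re P+O(V^{1/4})\big),\qquad|\eta|^2\le\exp\big(-\Re P+O(V^{1/4})\big).
\]

\emph{Conclusion.} Apply these bounds to $L_k$ and $\eta_j$ at $t+u$, and use \eqref{gap} and \eqref{slow}. For all $t\in S_j$ outside a set of probability $o(1)$, we obtain
\[
|L_k\eta_j^2|(t+u)\le\exp\big(-V^{1/3}+O(V^{1/4})\big)\le1/V,
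\]
as required. \qed

\section{Proof of Theorem \ref{uniform}}\label{secuniform}

The factor $N$ was lost after \eqref{key}, where we bounded the mean of $R_j^2$ over $S_j$ by extending it to all of $[T,2T]$. We recover it by including in the mollifier a polynomial approximation to $\one_{S_j}$. Take $A=3\times10^5$, so that $\|R_j\|_T\le0.7$ for large $T$. In view of the argument leading to \eqref{end}, it suffices to prove that $\PP_T(B_j)\le0.49/N+o(1)$.

Fix $j$ and $\epsilon>0$. The cone $C=\{x\in\RR^N:x_j=\max_kx_k\}$ has Gaussian measure $1/N$, and its boundary has measure zero. By completeness of the Hermite polynomials, there is a real polynomial $\psi$ with $\|\psi(\mathcal G)-\one_C(\mathcal G)\|_2<\epsilon$. Put $v=\psi(G)$ and $\beta=\|\psi(\mathcal G)\|_2\le N^{-1/2}+\epsilon$. The convergence of $G$ with all moments, together with \eqref{slow}, gives
\begin{equation}\label{v}
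\|v-\one_{S_j}\|_T\le\epsilon+o(1),\qquad\sup_{0\le u\le H}\|v(t+u)-v(t)\|_T=o(1).
\end{equation}
Let $\bv$ denote either of $\bv(\pm\delta)=\psi(\bG(\pm\delta))$. The vectors $\bG(\pm\delta)$ have bounded moments by \eqref{pmom}, and differ from $\bG(0)$ by $O(\delta\log y)=o(1)$ in $L^2$. So $\bv$ has bounded moments and $\|\bv\|_2\to\beta$.

We claim the following weighted form of \eqref{ratio}:
\begin{equation}\label{ratio2}
\|\bv\bQ_\tau\|_2^2\ll(1+\tau^2)^{3/2}\quad\text{uniformly},\qquad
\limsup_{T\to\infty}\|\bv\bQ_\tau\|_2^2\le4\beta^2(1+\tau^2)\quad\text{for each }\tau.
\end{equation}
The first part holds because $\|\bv\bQ_\tau\|_2\le\|\bv\|_6\|\bQ_\tau\|_3\ll\|\bQ_\tau\|_2^{3/2}$, by \eqref{moments}. For the second, split the Euler product as $\bQ_\tau=\bQ'\bQ''$, over $p\le y$ and $p>y$ respectively. Then $\bQ''$ is independent of $\bv\bQ'$, and $\|\bQ''\|_2\le\|\bQ_\tau\|_2$ by \eqref{local}. For fixed $\tau$, the same formula gives
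\[
\|\bQ'-1\|_2^2=\|\bQ'\|_2^2-1\ll_\tau(\delta\log y)^2=o(1),
\]
and $\bQ'$ has bounded moments by \eqref{moments}. Hence $\|\bv\bQ'\|_2\to\beta$, which proves \eqref{ratio2}.

Multiply \eqref{superpose} by $|\bv|^{1/2}$ and apply Minkowski's inequality. By \eqref{ratio2} the integrand is $O((1+\tau^2)^{-5/8})$, so dominated convergence applies as in Lemma \ref{euler} and gives
\[
\big\||\bv|^{1/2}\bL(\delta)^{1/2}\be(\alpha)\big\|_4\le6\sqrt\beta+o(1).
\]
As in Section \ref{secprop}, the short sums $v\eta_j^2$ and $v|\eta_j|^2$ therefore have $M\le36\beta+o(1)$. For $w=v\eta_j^2$ we have $w_0=v$, because the frequencies of $v$ are $T^{o(1)}$ and those of $L_j\eta_j^2-1$ exceed $T^{1/100}$. By Theorem \ref{twist},
\[
\widetilde R=|\av{vY_j}|+|\av{v(L_j\eta_j^2-1)}|\qquad\text{satisfies}\qquad\|\widetilde R\|_T\le0.7\beta+o(1).
\]
From \eqref{v} and $\|Y_j\|_T\ll1$ we get $\E_T\big||v|R_j-\widetilde R\big|=o(1)$. On $B_j$ we have $1\le|v|+|v-\one_{S_j}|$, so \eqref{key} gives
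\[
\PP_T(B_j)\le\E_T(\one_{B_j}\widetilde R)+\epsilon\|R_j\|_T+o(1)\le0.7\,(N^{-1/2}+\epsilon)\,\PP_T(B_j)^{1/2}+\epsilon+o(1).
\]
Letting $T\to\infty$ and then $\epsilon\to0$, we obtain $\limsup\PP_T(B_j)\le0.49/N$. \qed

\section{Computations}\label{comp}

It remains to check that Dousselin's bounds never exceed $10^{-5}/N$. Only the definitions of his constants are needed. Put $a=\fA\varkappa>1$ and $d=\frac12-2\varkappa>0$. After collecting terms, the definition of $\fC_1$ in \cite[Sections 2 and 8]{Do} reads
\begin{align*}
\frac{\fC_1(\fA)}{8\fC_5^2}={}&\Pi\,\varkappa\int_0^{1/\varkappa}(\fA-u)\,\fC_7(u)\dd u\\
&+\Pi'\Big[\frac{32(a\log a-\varkappa a+1)}{3\sqrt\pi(1-\theta)\varkappa}+\frac{256(a-1-\log a)}{9\pi(1-\theta)^2\varkappa}+\frac{a-1}d+\frac{2\varkappa}{d^2}\Big].
\end{align*}
Here $\Pi'$ is a positive Euler product, and each term in the bracket is non-negative. Also
\[
\Pi=\prod_p\Big(1+\frac{5p^5-6p^4+5p^2-4p+1}{(p-1)^5p(p+1)}\Big)>13,
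\]
since every factor exceeds $1$ and the first is $83/6$. By definition $\fC_7(u)\ge\frac12\fC_6(u)^2$, and each of $\fC_5^2$ and $\fC_6(u)^2$ is at least
\[
\frac{(e^\varrho+1)^2}{4\pi\varkappa\varrho}\Big(\frac{\Gamma(1/4)}{\Gamma(3/4)}\Big)^2
\]
for some $\varrho>0$. Since $(e^\varrho+1)^2\ge(2+\varrho)^2\ge8\varrho$ and $\varkappa<1/8$, this exceeds $16\times2.95^2/\pi>44$. Finally $\varkappa\int_0^{1/\varkappa}(\fA-u)\dd u\ge\fA/2$. Altogether,
\[
\fC_1(\fA)\ge8\times44\times13\times22\times\fA/2>5\times10^4\,\fA.
\]

For every $c>0$ we have $2\pi\big(1/(2\fA)-c/\fA^2\big)\le\pi/(8c)$. Taking $c=2\times10^5N$ shows that the right-hand side of \eqref{Do} is less than $2\times10^{-6}/N$. Taking $c=5\times10^4$ shows that the refined bound for $N=1$ is less than $8\times10^{-6}$. This completes the proof of Theorem \ref{main}. The numerical bounds in \cite[Theorem 1.2]{Do} are also all below $10^{-5}/N$, so they follow as well.

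\end{document}
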